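\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bV}{\mathbf V}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\tP}{\widetilde{\mathbf P}}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\f}{\mathfrak f}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\oW}{\overline W}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharpness of the disorder transition for random manifolds and for polymers with long memory}
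\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a fractional Brownian field from $\bbZ^D$ to $\bbR^d$, with Hurst index $H\in(0,1)$, placed in a random potential. For $D=1$ this is a directed polymer with long memory, and for $D\ge2$ it is a disordered elastic manifold. We prove that, for all $D$, $d$ and $H$, there is a single critical inverse temperature $\beta_c$. Below it the normalized partition function converges to a positive limit, and above it the partition function decays exponentially in the volume. Junk and Lacoin proved the corresponding statement for random walks, using the Markov property. Our proof replaces this property by an interpolation inequality for multilinear polynomials with nonnegative coefficients. We also show that $\beta_c>0$ if and only if $Hd>D$, and that for $\beta<\beta_c$ the convergence holds in $L^p$ for all $p<1+D/(Hd)$, at a polynomial rate.
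\end{abstract}

\maketitle

\section{Introduction}

Fix an internal dimension $D\ge1$, a transversal dimension $d\ge1$ and an exponent $H\in(0,1)$. Under the probability $P$, let $X=(X_v)_{v\in\bbZ^D}$ be the centered Gaussian field with values in $\bbR^d$ whose coordinates are independent and satisfy
\begin{equation}\label{fbm}
X_0=0,\qquad E\big[(X^i_u-X^i_v)^2\big]=\sigma^2|u-v|^{2H},
\end{equation}
where $\sigma>0$ and $|\cdot|$ is the Euclidean norm. This is the restriction to the lattice of the fractional Brownian field on $\bbR^D$, whose formal energy is $\int|(-\Delta)^{(D+2H)/4}X|^2$ (see \cite{LSSW16}). For $D=1$ it is a fractional Brownian motion. For $D=3$ and $H=1/2$ it is the membrane with bending energy $\int|\Delta X|^2$. It is a random walk only when $D=1$ and $H=1/2$.

\smallskip

The environment, whose law is denoted by $\bbP$, is built from i.i.d.\ variables $(\omega_{v,x})_{v\in\bbZ^D,x\in\bbZ^d}$ with mean zero and variance one, such that
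\begin{equation}\label{moments}
\lambda(\beta):=\log\bbE\big[e^{\beta\omega_{v,x}}\big]<\infty\qquad\text{for all }\beta\in\bbR .
\end{equation}
We turn them into a potential on $\bbR^d$ by means of independent offsets $U=(U_v)_{v\in\bbZ^D}$, uniform on $[0,1)^d$, which are also part of the environment. For $\beta\ge0$ and $y\in\bbR^d$ we set
\[
\zeta_{v,x}:=e^{\beta\omega_{v,x}-\lambda(\beta)},\qquad \zeta_v(y):=\zeta_{v,\lfloor y+U_v\rfloor},
\]
and we call $\lfloor y+U_v\rfloor$ the \emph{cell} of $y$ at $v$. The \emph{layers} $\zeta_v(\cdot)$ are i.i.d., and the offsets make each of them stationary under all translations of $\bbR^d$. With $\Lambda_L:=\{v\in\bbZ^D: 1\le|v|_\infty\le L\}$, the Gibbs measure and the normalized partition function are
\begin{equation}
P^\beta_{\omega,L}(\dd X):=\frac1{W^\beta_L}\prod_{v\in\Lambda_L}\zeta_v(X_v)\,P(\dd X),\qquad W^\beta_L:=E\Big[\prod_{v\in\Lambda_L}\zeta_v(X_v)\Big].
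\end{equation}
The sequence $(W^\beta_L)_{L\ge1}$ is a positive martingale with mean one, and we write $W^\beta_\infty$ for its limit. The free energy is
\begin{equation}\label{deff}
\f(\beta):=\limsup_{L\to\infty}\frac{\bbE[\log W^\beta_L]}{|\Lambda_L|}=\limsup_{L\to\infty}\frac{\log W^\beta_L}{|\Lambda_L|}\le0 ,
\end{equation}
where the equality holds almost surely by Lemma~\ref{conc} below. As for directed polymers \cite{C17}, we speak of \emph{weak disorder} if $W^\beta_\infty>0$ a.s., of \emph{strong disorder} if $W^\beta_\infty=0$ a.s., and of \emph{very strong disorder} if $\f(\beta)<0$.

\smallskip

The transition is called sharp if there is no interval of temperatures on which $W^\beta_L$ tends to zero more slowly than exponentially. For directed polymers, sharpness was conjectured in \cite{CH06,CY06}. It was proved by Junk and Lacoin, first for the simple random walk in an environment bounded from above \cite{JL24}, and then for general environments and random walks \cite{JL25}. Their proof follows the law of the endpoint in time. It shows that this law is localized when the partition function is large, and then restarts the polymer from its favorite site. Both steps use the Markov property. When $H\ne1/2$ the position of the endpoint does not determine the law of the future, and when $D\ge2$ there is no endpoint at all.

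\smallskip

Manifolds in a random potential are the natural higher dimensional version of directed polymers, and have long been studied in physics \cite{HH90,MP91}. See \cite{DEHP24} for rigorous results at zero temperature. The purpose of this paper is to prove sharpness for the fields \eqref{fbm}, in every internal dimension, by an argument in which time plays no role.

\section{Results}

\subsection{A single critical point}

\begin{theorem}\label{main}
For all $D,d\ge1$ and $H\in(0,1)$, there exists $\beta_c\in[0,\infty]$ such that
\begin{itemize}
\item[(a)] weak disorder holds for every $\beta<\beta_c$,
\item[(b)] very strong disorder holds for every $\beta>\beta_c$.
\end{itemize}
Moreover, $\beta_c>0$ if and only if $Hd>D$.
\end{theorem}

In particular, very strong disorder holds for all $\beta>0$ in the marginal case $Hd=D$. For the simple random walk this is the case $d=2$, which was settled by Lacoin \cite{L10}. If $\omega$ is unbounded from above then $\beta_c<\infty$ (Remark~\ref{finite}), so that the transition is nontrivial whenever $Hd>D$.

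\begin{remark}
Our method lowers $\beta$ slightly several times, and it does not decide whether weak disorder holds at $\beta_c$ itself. For random walks this is proved in \cite{JL25} when $\beta_c$ exceeds the $L^2$ threshold. We also obtain nothing on the roughness exponent for $\beta>\beta_c$.
\end{remark}

\subsection{Integrability in the weak disorder phase}

Part (a) is a consequence of a quantitative statement. We set
\[
p_c:=1+\frac{D}{Hd}.
\]

\begin{theorem}\label{Lp}
If $\beta<\beta_c$ and $1<p<p_c$, there exist $c,C>0$ such that for all $L\ge1$,
\[
\bbE\big[|W^\beta_\infty-W^\beta_L|^p\big]\le CL^{-c}.
\]
\end{theorem}

For $D=1$ and $H=1/2$ we have $p_c=1+2/d$, which is the integrability threshold of the simple random walk polymer at its critical point \cite{JL24,JL25}. Theorem~\ref{Lp} allows us to show that the disorder has no effect on large scales in the whole subcritical phase. For the simple random walk this is the theorem of Comets and Yoshida \cite{CY06}.

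\begin{corollary}\label{clt}
Let $\beta<\beta_c$ and $t_1,\dots,t_k\in[-1,1]^D$. The law of $(L^{-H}X_{\lfloor Lt_i\rfloor})_{i\le k}$ under $P^\beta_{\omega,L}$ converges weakly, in $\bbP$-probability, to that of the fractional Brownian field at $(t_i)_{i\le k}$.
\end{corollary}

\subsection{Organization of the paper}

Section~\ref{tools} collects our tools. The main one is Proposition~\ref{interp}, which says that, at the price of a small increase of $\beta$, the disorder can be removed at little cost from one of many disjoint regions.

In Section~\ref{proofmain} we derive the results from these tools and from Proposition~\ref{smeared}, a uniform $L^p$ bound for a partition function in which the height at the origin is averaged. Propositions~\ref{smeared} and~\ref{interp} are proved in Sections~\ref{secsmeared} and~\ref{secinterp} respectively. The estimates on the Gaussian field are proved in Appendix~\ref{appgauss}.

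The constants $c,C$ may change from line to line and never depend on $L$. We write $\cH(\cdot\,|\,\cdot)$ for the relative entropy, and we often omit the superscript $\beta$.

\section{Preliminary tools}\label{tools}

\subsection{Inequalities for positive chaoses}

A \emph{site} is a pair $e=(v,x)\in\bbZ^D\times\bbZ^d$. A \emph{positive chaos} is a countable family $\bV=(V_i)_i$ of the form
\[
V_i=\sum_S c_{i,S}\prod_{e\in S}\zeta_e ,
\]
where $S$ runs over finite sets of sites, and the coefficients $c_{i,S}\ge0$ may depend on $U$ but not on $\omega$ or $\beta$. Decomposing according to the cells visited by $X$ shows that $W_L$ is a positive chaos with one coordinate. We write $|\bV|$ for the $\ell^2$ norm, and
\[
\|\bV\|_{p,\beta}:=\bbE\big[|\bV|^p\big]^{1/p}\quad\text{at inverse temperature }\beta .
\]
Let $\partial_e$ be the derivative with respect to $\zeta_e$. For $A\subset\bbZ^D$ we let $\nabla_A\bV$ be the family $(\partial_eV_i)$ indexed by $i$ and by $e\in A\times\bbZ^d$, and we set $\nabla:=\nabla_{\bbZ^D}$. We let $\bbE_A$ denote integration over $(\omega_e)_{e\in A\times\bbZ^d}$, which amounts to replacing the corresponding $\zeta_e$ by one. Both $\nabla_A\bV$ and $\bbE_A\bV$ are positive chaoses.

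\begin{proposition}\label{interp}
Let $p\in(1,2]$ and $0<\beta<\beta'$. There exist $C>0$ and $\theta\in(0,1)$ such that the following holds for every positive chaos $\bV$ with $\|\bV\|_{p,\beta'}<\infty$.
\begin{itemize}
\item[(i)] We have $\|\bV\|_{p,\beta}\le\|\bV\|_{p,\beta'}$ and $\|\nabla\bV\|_{p,\beta}\le C\|\bV\|_{p,\beta'}$.
\item[(ii)] For every $K\ge1$ and all disjoint sets $B_1,\dots,B_K\subset\bbZ^D$,
\[
\|\bV\|_{p,\beta}\le8\,\Big(\max_{j\le K}\|\bbE_{B_j}\bV\|_{p,\beta'}\Big)^{1-\theta^K}\,\|\bV\|_{p,\beta'}^{\theta^K}.
\]
\end{itemize}
\end{proposition}

We also need a Poincar\'e inequality in $L^p$.

\begin{lemma}\label{poincare}
Let $p\in(1,2]$ and $\beta>0$. There is a constant $C$ such that for every $A\subset\bbZ^D$ and every positive chaos $V\in L^2$ with one coordinate,
\[
\|V-\bbE_AV\|_{p,\beta}\le C\|\nabla_AV\|_{p,\beta}.
\]
\end{lemma}

\begin{proof}
We use two classical facts. First, for $p\le2$, the $L^p$ norm of a martingale started from zero is at most $C_p$ times that of the square root of its predictable bracket \cite{B73}. Second, for any filtration $(\cG_k)$, any random variables $(f_k)$ and $1<p<\infty$, Stein's inequality \cite[Chapter IV]{S70} states that
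\[
\Big\|\Big(\sum_k\bbE[f_k|\cG_k]^2\Big)^{1/2}\Big\|_p\le C_p\Big\|\Big(\sum_kf_k^2\Big)^{1/2}\Big\|_p .
\]
Enumerate $A\times\bbZ^d$ as $e_1,e_2,\dots$, and let $\cG_k$ be generated by $U$, by the $\omega_e$ outside $A\times\bbZ^d$ and by $\omega_{e_1},\dots,\omega_{e_k}$. The increments of the martingale $\bbE[V|\cG_k]$ are $(\zeta_{e_k}-1)\bbE[\partial_{e_k}V|\cG_{k-1}]$, and the two facts give the result.
\end{proof}

\subsection{The size-biased measure}

The following concentration estimate is essentially that of Liu and Watbled \cite{LW09}.

\begin{lemma}\label{conc}
Let $Y_1,\dots,Y_N$ be independent positive random fields on $\bbR^d$ such that $\bbE[Y_k(y)^{\pm1}]\le M$ for all $k$ and $y$. Let $\nu$ be a probability measure on $(\bbR^d)^N$, and set $F:=\log\int\prod_kY_k(y_k)\,\nu(\dd y)$. Then, for $|t|\le1$,
\[
\bbE\big[e^{t(F-\bbE F)}\big]\le e^{2M^2t^2N}.
\]
\end{lemma}

\begin{proof}
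Let $F^{(k)}$ be obtained from $F$ by replacing $Y_k$ by one. Then $e^{F-F^{(k)}}$ is the integral of $Y_k$ against a probability measure which is independent of $Y_k$. By Jensen's inequality, the conditional mean of $e^{\pm(F-F^{(k)})}$ given $(Y_j)_{j\ne k}$ is at most $M$. The $k$-th increment $\Delta_k$ of the Doob martingale of $F$ is also that of $F-F^{(k)}$, so that $\bbE[e^{|\Delta_k|}|Y_1,\dots,Y_{k-1}]\le2M^2$. We conclude using $e^{tx}\le1+tx+t^2e^{|x|}$.
\end{proof}

Given $L$, we define a joint law for the field and the environment by
\[
\tP(\dd X,\dd\zeta):=\prod_{v\in\Lambda_L}\zeta_v(X_v)\,P(\dd X)\,\bbP(\dd\zeta).
\]
This is the usual spine construction (see \cite{B04,JL24}). Under $\tP$ the environment has law $W_L\cdot\bbP$, and the conditional law of $X$ given the environment is $P^\beta_{\omega,L}$. By the stationarity of the layers, $X$ has law $P$ and is independent of the fields $Y_v:=\zeta_v(X_v+\cdot)$, $v\in\Lambda_L$, which are i.i.d. The next lemma turns information on the free energy into information on $\tP$.

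\begin{lemma}\label{swap}
For each $\beta>0$ there is a constant $C$ such that for all $L\ge 1$,
\[
\bbE[W_L\log W_L]\le C\sqrt{|\Lambda_L|\,\big|\bbE[\log W_L]\big|}.
\]
\end{lemma}

\begin{proof}
Set $N:=|\Lambda_L|$ and $\bQ:=W_L^{-1}\tP$. This is a probability measure under which the environment has law $\bbP$, and
\[
h:=\cH(\bQ|\tP)=-\bbE[\log W_L]\le\lambda(\beta)N .
\]
For $x\in(\bbR^d)^{\Lambda_L}$, let $F(x,Y):=\log E'[\prod_vY_v(X'_v-x_v)]$, where $E'$ averages over a copy $X'$ of $X$. Then $\log W_L=F(X,Y)$. Let $\varphi(x):=\tE[F(x,Y)]$. By the entropy inequality and Lemma~\ref{conc}, applied conditionally on $X$, we have for $t\in(0,1]$
\[
t\,\bQ[\varphi(X)-F(X,Y)]\le h+Ct^2N .
\]
Since $\bQ[F(X,Y)]=-h\le0$, optimizing over $t$ gives
\begin{equation}\label{swap1}
\bQ[\varphi(X)]\le C\sqrt{Nh}.
\end{equation}

It remains to replace $\bQ$ by $P$ in \eqref{swap1}. Let $|\cdot|_*$ and $\langle\cdot,\cdot\rangle_*$ be the Cameron--Martin norm and scalar product of $(X_v)_{v\in\Lambda_L}$. Talagrand's inequality \cite{T96} states that any law $\nu$ can be coupled with $P$ in such a way that the mean squared $|\cdot|_*$-distance is at most $2\cH(\nu|P)$. We can thus find a pair $(X,g)$, independent of $Y$, such that $X$ has law $P$, $X+g$ has the law of $X$ under $\bQ$, and the mean of $|g|_*^2$ is at most $2h$. By the Cameron--Martin formula and Jensen's inequality,
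\begin{equation}\label{swap2}
F(X+g,Y)=\log E'\Big[e^{-\langle g,X'\rangle_*-|g|_*^2/2}\prod_vY_v(X'_v-X_v)\Big]\ge F(X,Y)-\langle g,m\rangle_*-\frac{|g|^2_*}2 ,
\end{equation}
where $m$ is the barycenter of $P^\beta_{\omega,L}$ in the environment determined by $(X,Y)$. Talagrand's inequality also gives $|m|_*^2\le2\cH(P^\beta_{\omega,L}|P)$, and
\[
\tE\big[\cH(P^\beta_{\omega,L}|P)\big]=\tE\Big[\sum_{v\in\Lambda_L}\log\zeta_v(X_v)\Big]-\bbE[W_L\log W_L]\le CN .
\]
Taking expectations in \eqref{swap2} and using the Cauchy--Schwarz inequality, we obtain $\bQ[\varphi(X)]\ge\bbE[W_L\log W_L]-C\sqrt{Nh}$. Together with \eqref{swap1}, this proves the lemma.
\end{proof}

\begin{remark}\label{finite}
Restricting $W_L$ to the fields which visit the same cells as the spine gives $\bbE[W_L\log W_L]\ge(\beta\lambda'(\beta)-\lambda(\beta)-C)|\Lambda_L|$, where $C|\Lambda_L|$ bounds the Shannon entropy of these cells and $C$ does not depend on $\beta$. If $\omega$ is unbounded from above, Lemma~\ref{swap} therefore shows that $\f(\beta)<0$ for all large $\beta$.
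\end{remark}

\subsection{Separation of scales}

For $s\ge1$ we let $Z_s$ be uniform on $[-s,s)^d$ and independent of $X$, and we write $X+Z_s$ for the field $(X_v+Z_s)_v$. The next lemma says that the field far from the origin is almost independent of the field near the origin, and does not remember that $X_0=0$. The events $\cG$ which appear in it are defined on an extension of the probability space of $X$, and do not involve the environment.

\begin{lemma}\label{sep}
Let $F$ and $G$ denote nonnegative measurable functions.
\begin{itemize}
\item[(i)] For $s\ge1$ there is an event $\cG$ with $P(\cG^c)\le Ce^{-cs^2}$ such that, whenever $G$ depends only on $(X_v)_{v\ne0}$,
\[
E[G(X)\ind_\cG]\le Cs^d\,E[G(X+Z_s)].
\]
\item[(ii)] Fix $\delta,\eps\in(0,1)$. Let $L$ be large, $L^{1-\delta}\le R\le L$, $1\le r\le RL^{-\eps}$ and $s=L^{H+\delta}$. There is an event $\cG$, with $P(\cG^c)\le C_kL^{-k}$ for every $k$, such that
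\[
E[F(X)G(X)\ind_\cG]\le CL^{2d\delta}\,E[F(X)]\,E[G(X+Z_s)]
\]
whenever $F$ depends only on $(X_v)_{v\in\Lambda_r}$ and $G$ depends only on $(X_v)_{|v|_\infty>R}$.
\item[(iii)] If $0<r\le|v|$, the conditional law of $X_v$ given $(X_u)_{|u-v|\ge r}$ has a density bounded by $Cr^{-Hd}$.
\end{itemize}
\end{lemma}

Item (iii) is Pitt's local nondeterminism \cite{P78}.

\section{Proof of the main results}\label{proofmain}

\subsection{Overview}

We define $\beta_c:=\sup\{\beta\ge0:\f(\beta)=0\}$, so that part (b) of Theorem~\ref{main} holds by definition. Our task is to show that if $\f(\beta_*)=0$, then weak disorder holds at every $\beta<\beta_*$. The starting point is a bound on the \emph{smeared} partition function
\[
\oW_{L,s}:=E\Big[\prod_{v\in\Lambda_L}\zeta_v(X_v+Z_s)\Big].
\]

\begin{proposition}\label{smeared}
If $\f(\beta_*)=0$ and $1<p<p_c$, then
\[
\sup_{L\ge1}\ \sup_{s\ge L^H}\ \|\oW_{L,s}\|_{p,\beta_*}<\infty .
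\]
\end{proposition}

When $Hd\le D$ this bound turns out to be impossible unless $\beta_*=0$. When $Hd>D$ we use Proposition~\ref{interp}(ii) twice. The first use shows that the gradient of $\oW_{L,s}$ is polynomially small. The second one removes the disorder from an annulus. This decouples the neighborhood of the origin from the rest of the box, and transfers the estimate to $W_L$.

\subsection{The criterion for $\beta_c>0$}

Assume that $Hd\le D$ and that $\f(\beta_*)=0$ for some $\beta_*>0$. Fix $p\in(1,2)$, so that $p<p_c$, and $\beta\in(0,\beta_*)$. Take $s=L^H$. By Proposition~\ref{smeared} and two applications of Proposition~\ref{interp}(i), the norm $\|\nabla\nabla\oW_{L,s}\|_{p,\beta}$ is bounded in $L$. By Jensen's inequality, the same is true of the norm of $\bbE_{\bbZ^D}\nabla\nabla\oW_{L,s}$.

For $u\ne v$ in $\Lambda_L$, the coordinate $\bbE_{\bbZ^D}[\partial_{(u,x)}\partial_{(v,y)}\oW_{L,s}]$ is the probability that $X_u+Z_s$ and $X_v+Z_s$ lie in the cells $x$ and $y$. With probability at least $1/2$, this pair of cells belongs to a set of cardinality at most $Cs^d|u-v|^{Hd}$. By the Cauchy--Schwarz inequality, for every value of $U$,
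\[
\big|\bbE_{\bbZ^D}\nabla\nabla\oW_{L,s}\big|^2\ge cL^{-Hd}\sum_{u\ne v\in\Lambda_L}|u-v|^{-Hd}\ge c\log L .
\]
This is a contradiction, and hence $\beta_c=0$.

\smallskip

Assume now that $Hd>D$, and set $\chi:=e^{\lambda(2\beta)-2\lambda(\beta)}-1$. With $X'$ an independent copy of $X$, we have
\[
\bbE[W_L^2]\le\sum_{k\ge0}\frac{\chi^k}{k!}\sum_{\substack{v_1,\dots,v_k\ne0\\ \text{distinct}}}P^{\otimes2}\big(\forall j\le k,\ |X_{v_j}-X'_{v_j}|_\infty\le1\big).
\]
By Lemma~\ref{sep}(iii), the probability is at most $\prod_{j\le k}C\sum_{i<j}|v_j-v_i|^{-Hd}$, where $v_0=0$. The inner sum is thus at most $C^kk!$, and $W_L$ is bounded in $L^2$ for small $\beta$. For such $\beta$ we have $\bbP(W_\infty>0)>0$, so $\f(\beta)=0$ by \eqref{deff}. Hence $\beta_c>0$.

\subsection{Two estimates below the critical point}

For the rest of this section we assume that $Hd>D$, so that $p_c<2$. We fix $0<\beta_0<\beta_1<\beta_*$ with $\f(\beta_*)=0$, and $1<p<q<p_c$.

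\begin{lemma}\label{two}
There exist $C,\kappa>0$ such that for all $L\ge2$, $s\ge L^H$ and $\beta\in(0,\beta_1]$,
\begin{align}
\|W_L\|_{q,\beta}+\|\nabla W_L\|_{p,\beta}&\le L^C,\label{poly}\\
\|\nabla\oW_{L,s}\|_{p,\beta}&\le CL^{-\kappa}.\label{small}
\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{sep}(i) with $s=L^D$ gives
\[
W_L\le CL^{Dd}\,\oW_{L,L^D}+E\Big[\ind_{\cG^c}\prod_{v\in\Lambda_L}\zeta_v(X_v)\Big].
\]
By Minkowski's inequality, the $L^2$ norm of the last term is at most $e^{CL^D}P(\cG^c)$, which is bounded. Proposition~\ref{smeared} then yields $\|W_L\|_{q,\beta_*}\le CL^{Dd}$, and \eqref{poly} follows from Proposition~\ref{interp}(i).

Next, fix $\beta'\in(\beta_1,\beta_*)$. By Propositions~\ref{smeared} and~\ref{interp}(i), we have $\|\nabla\oW_{L,s}\|_{p,\beta'}\le C$. The coordinate $\bbE_{\bbZ^D}[\partial_{(v,x)}\oW_{L,s}]$ is the probability that $X_v+Z_s$ lies in the cell $x$. These probabilities are at most $s^{-d}$ and their sum over $x$ is one, so that
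\[
\big|\bbE_{\bbZ^D}\nabla\oW_{L,s}\big|^2\le|\Lambda_L|s^{-d}\le CL^{D-Hd}.
\]
Proposition~\ref{interp}(ii), with $K=1$ and $B_1=\bbZ^D$, gives \eqref{small} at $\beta_1$. Smaller values of $\beta$ follow by monotonicity.
\end{proof}

\subsection{Lowering the growth exponent}

For $\beta\in(0,\beta_1]$ we set
\[
a(\beta):=\limsup_{L\to\infty}\frac{\log\|W_L\|_{p,\beta}}{\log L},
\]
which is nonnegative, and finite by \eqref{poly}. We consider the gradient with respect to the outer part of the box,
\[
\bV_L:=\nabla_{\Lambda_{2L}\setminus\Lambda_L}W_{2L}.
\]
In the next statement, the gain $\kappa/2$ does not depend on the difference $\beta'-\beta$. This is what allows us to iterate it.

\begin{proposition}\label{step}
If $0<\beta<\beta'\le\beta_1$, then $\|\bV_L\|_{p,\beta}\le L^{a(\beta')-\kappa/2}$ for all large $L$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1)$ with $2d\delta\le\kappa/8$, and an integer $K$ to be chosen below. Set $r_j:=L^{1-\delta+j\delta/K}$ for $0\le j\le K$, and $B_j:=\Lambda_{r_j}\setminus\Lambda_{r_{j-1}}$. Fix $j\ge1$, and write $r=r_{j-1}$, $R=r_j$ and $O=\Lambda_{2L}\setminus\Lambda_R$. The coordinate of $\bbE_{B_j}\bV_L$ with index $e=(v,x)$ equals $E[F(X)G_e(X)]$, where
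\[
F(X):=\prod_{u\in\Lambda_r}\zeta_u(X_u),\qquad G_e(X):=\ind_{\{\lfloor X_v+U_v\rfloor=x\}}\prod_{u\in O\setminus\{v\}}\zeta_u(X_u).
\]
Apply Lemma~\ref{sep}(ii) with $\eps=\delta/K$. Since $E[F(X)]=W_r$ and $E[G_e(X+Z_s)]=\bbE_{\Lambda_R}[\partial_e\oW_{2L,s}]$, we obtain
\begin{equation}\label{decouple}
|\bbE_{B_j}\bV_L|\le CL^{2d\delta}\,W_r\,\big|\bbE_{\Lambda_R}\nabla_O\oW_{2L,s}\big|+\sum_{v\in O}E\Big[\ind_{\cG^c}\prod_{u\in(\Lambda_r\cup O)\setminus\{v\}}\zeta_u(X_u)\Big],
\end{equation}
where the $\ell^2$ norm of the contribution of $\cG^c$ has been bounded by its $\ell^1$ norm.

Each term of the last sum has mean $P(\cG^c)$. It is also bounded by a conditional expectation of $W_{2L}$, so that its $L^q$ norm at $\beta'$ is at most $(2L)^C$. By H\"older's inequality, the $L^p$ norm of the sum decays faster than any power of $L$.

The two random factors in the first term of \eqref{decouple} depend on disjoint sets of layers, and are therefore independent. We have $\|W_r\|_{p,\beta'}\le\|W_L\|_{p,\beta'}\le L^{a(\beta')+o(1)}$, and the other factor is controlled by \eqref{small} and Jensen's inequality. Hence, for $L$ large,
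\[
\max_{j\le K}\|\bbE_{B_j}\bV_L\|_{p,\beta'}\le L^{a(\beta')-3\kappa/4}.
\]
By \eqref{poly} we also have $\|\bV_L\|_{p,\beta'}\le(2L)^C$, with $C$ independent of $K$. Proposition~\ref{interp}(ii) gives the result if $K$ is chosen large enough.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{Lp}]
By Lemma~\ref{poincare}, we have $\|W_{2L}-W_L\|_{p,\beta}\le C\|\bV_L\|_{p,\beta}$. Summing over dyadic values of $L$, we deduce from Proposition~\ref{step} that
\[
a(\beta)\le\max\big(a(\beta')-\kappa/2,\,0\big)\qquad\text{for all }0<\beta<\beta'\le\beta_1 .
\]
Since $a(\beta_1)<\infty$, finitely many applications of this inequality show that $a(\beta')=0$ for every $\beta'<\beta_1$. Using Proposition~\ref{step} once more, we obtain
\begin{equation}\label{final}
\|W_{2L}-W_L\|_{p,\beta_0}\le C\|\bV_L\|_{p,\beta_0}\le CL^{-\kappa/2}.
\end{equation}
As $\beta_0\in(0,\beta_c)$ is arbitrary, this proves Theorem~\ref{Lp}.

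It remains to check that $W_\infty>0$ almost surely at $\beta_0$. Fix $R$ and set $W'_L:=\bbE_{\Lambda_R}W_L$ for $L\ge R$. This martingale does not depend on the layers in $\Lambda_R$. Decomposing according to the cells $\mathbf x=(x_v)_{v\in\Lambda_R}$ visited by $X$, we can write
\[
W'_L=\sum_{\mathbf x}M_L(\mathbf x),\qquad W_L=\sum_{\mathbf x}M_L(\mathbf x)\prod_{v\in\Lambda_R}\zeta_{v,x_v},
\]
where the $M_L(\mathbf x)$ are nonnegative martingales which are bounded in $L^p$. Both identities remain true for $L=\infty$, because Fatou's lemma gives one inequality and both sides have mean one. Thus $\{W_\infty>0\}=\{W'_\infty>0\}$ up to a null set, for every $R$. This event has positive probability, and hence probability one by Kolmogorov's zero-one law.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{clt}]
We use the scheme of \cite{L25a}. Let $\Phi$ be continuous with values in $[0,1]$, and let $\Phi_L(X)$ be its value at $(L^{-H}X_{\lfloor Lt_i\rfloor})_{i\le k}$. Set $W_n(\Phi_L):=E[\Phi_L\prod_{v\in\Lambda_n}\zeta_v(X_v)]$. Since $0\le\partial_eW_n(\Phi_L)\le\partial_eW_n$, Lemma~\ref{poincare} and \eqref{final} give
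\[
\|W_L(\Phi_L)-W_R(\Phi_L)\|_{p,\beta}\le CR^{-\kappa/2}\qquad\text{for all }L\ge R .
\]
For fixed $R$, the covariances between $(X_v)_{v\in\Lambda_R}$ and $L^{-H}X_{\lfloor Lt_i\rfloor}$ tend to zero. Hence $E[\Phi_L\,|\,(X_v)_{v\in\Lambda_R}]$ converges to the constant $\bar\Phi:=\lim_LE[\Phi_L]$, and $W_R(\Phi_L)\to W_R\bar\Phi$. Letting $R\to\infty$, we get $W_L(\Phi_L)\to W_\infty\bar\Phi$ in probability, and we divide by $W_L\to W_\infty>0$.
\end{proof}

\section{Proof of Proposition~\ref{smeared}}\label{secsmeared}

The proposition plays the role of the finite volume criteria of \cite{CV06,JL25}. The idea is that blocks with a large smeared partition function reveal the presence of the spine. If they were too frequent, they would carry more information than is needed to describe where they are, and $\bbE[W_L\log W_L]$ would grow like the volume.

We work at $\beta_*$. By Lemma~\ref{swap},
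\begin{equation}\label{zerorate}
\liminf_{L\to\infty}L^{-D}\,\bbE[W_L\log W_L]=0 .
\end{equation}
Fix an integer $\ell\ge1$, as well as $s\ge\ell^H$ and $u\ge1$, and set $\pi:=\bbE[\oW_{\ell,s}\ind_{\{\oW_{\ell,s}\ge u\}}]$. We may assume that $\pi>0$. We show that for every $\eps\in(0,1)$ there is a constant $C_\eps$, which does not depend on $\ell$, $s$ or $u$, such that
\begin{equation}\label{tail}
\log u\le\Big(\frac{Hd}{D}(1+\eps)+d\eps\Big)\log\frac1\pi+C_\eps .
\end{equation}
This gives $\pi\le C_\gamma u^{-\gamma}$ for every $\gamma<D/(Hd)$, and the proposition follows by integrating against $u^{p-2}\dd u$.

\subsection{Marking blocks}

The blocks are the disjoint sets $b+\Lambda_\ell$ with $b\in(2\ell+1)\bbZ^D$. We arrange them in cubic groups of $M^D$ blocks, where $M:=\lceil\pi^{-(1+\eps)/D}\rceil$. For $L$ large we keep a maximal cube of groups contained in $\Lambda_L$. The number $N$ of blocks which are kept is of order $L^D$.

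We add to the environment an independent variable $\xi$, uniform on $[-s,s)^d$ under both $\bbP$ and $\tP$. For $y\in\bbZ^d$, let $A_b(y)$ be the event that $\oW_{\ell,s}\ge u$ in the shifted environment $(\zeta_{b+v}(2sy-\xi+\cdot))_{v\in\Lambda_\ell}$. Under $\bbP$ and given $\xi$, events associated with distinct blocks are independent, and each has probability at most $\pi/u$.

Let $y_b\in\bbZ^d$ be defined by the condition $z_b:=X_b+\xi-2sy_b\in[-s,s)^d$. We say that $b$ is \emph{marked} if $A_b(y_b)$ occurs. In the shifted coordinates the spine is $(z_b+X_{b+v}-X_b)_v$, and $z_b$ is uniform and independent of $X$. Since $X$ has stationary increments, the shifted environment has law $\oW_{\ell,s}\cdot\bbP$ under $\tP$. Therefore
\[
\tP(b\text{ is marked})=\pi .
\]
Let $\Sigma:=\{(b,y_b):b\text{ is marked}\}$. For each possible value $\varsigma$ of $\Sigma$, set $A_\varsigma:=\bigcap_{(b,y)\in\varsigma}A_b(y)$. The function of the environment
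\[
T:=\sum_\varsigma\tP(\Sigma=\varsigma)\,(u/\pi)^{|\varsigma|}\,\ind_{A_\varsigma}
\]
satisfies $\tE[T/W_L]=\bbE[T]\le1$, so that $\tE[\log W_L]\ge\tE[\log T]$ by Jensen's inequality. Keeping only the term $\varsigma=\Sigma$ in $T$, we obtain
\begin{equation}\label{info}
\bbE[W_L\log W_L]\ge N\pi\log(u/\pi)-\mathrm S(\Sigma),
\end{equation}
where $\mathrm S$ denotes the Shannon entropy under $\tP$.

\subsection{The entropy of the marks}

We use the fact that a random element of $\bbZ^d$ whose norm has mean $m$ has entropy at most $d\log(1+m)+C$. Choose a reference block at the same position in each group, and let $b^*$ be the reference block of the group of $b$.

If $b^*$ and $c^*$ belong to adjacent groups, the mean of $|y_{b^*}-y_{c^*}|$ is at most $CM^H$, because $s\ge\ell^H$. Revealing these differences along a spanning tree, we see that the entropy of the family $(y_{b^*})$ is at most
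\[
C\log L+CNM^{-D}\log(2M)\le C\log L+C_\eps N\pi .
\]
The indicator that a given block is marked has entropy at most $\pi\log(e/\pi)$. The $L^{1/\eps}$ norm of $y_b-y_{b^*}$ is at most $C_\eps M^H$, so H\"older's inequality gives
\[
\tE\big[\,|y_b-y_{b^*}|\ \big|\ b\text{ is marked}\big]\le C_\eps M^H\pi^{-\eps}.
\]
Now $\Sigma$ is determined by $(y_{b^*})$, by the marks, and by the differences $y_b-y_{b^*}$ for marked $b$. By subadditivity of the entropy,
\[
\mathrm S(\Sigma)\le C\log L+N\pi\Big(\log\frac1\pi+d\log(M^H\pi^{-\eps})+C_\eps\Big).
\]
We insert this in \eqref{info}, divide by $N\pi$ and let $L\to\infty$ along a subsequence given by \eqref{zerorate}. This yields $\log u\le d\log(M^H\pi^{-\eps})+C_\eps$, which implies \eqref{tail}. \qed

\section{Proof of Proposition~\ref{interp}}\label{secinterp}

We compare the derivative of $\bbE[|\bV|^p]$ in $\beta$ with an entropy, as in Gross's proof of hypercontractivity \cite{G75}. The monotonicity in $\beta$ of convex functionals goes back to \cite{CY06}. A quantitative use of a small change of $\beta$ appears in \cite{L25b}, and a lower bound on the derivative of the free energy by the overlap is obtained in \cite{LSWZ26} by a one-site computation.

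\subsection{A one-site estimate}

For a nonnegative random variable $\Psi$ we write $\Ent(\Psi):=\bbE[\Psi\log\Psi]-\bbE[\Psi]\log\bbE[\Psi]$. In this subsection, $\zeta=e^{\beta\omega-\lambda(\beta)}$ is the weight of a single site.

\begin{lemma}\label{onesite}
Let $p\in(1,2]$ and let $J\subset(0,\infty)$ be compact. There is a constant $C$ such that for all $\beta\in J$, all $n\ge1$ and all $a,b\in[0,\infty)^n$ with $a+b\ne0$, the vector $w:=a+\zeta b$ satisfies
\[
\bbE\big[|b|^2|w|^{p-2}\big]+\sum_{i\le n}\Ent\big(w_i^2|w|^{p-2}\big)\le C\,\partial_\beta\bbE\big[|w|^p\big].
\]
\end{lemma}

\begin{proof}
By homogeneity we assume that $|a+b|=1$. Since the coordinates are nonnegative, we have for $z>0$
\begin{equation}\label{sandwich}
\min(1,z)\le|a+zb|\le\max(1,z),\qquad\big||a+zb|-1\big|\le|b|\,|z-1| .
\end{equation}
The function $\Phi(z):=|a+zb|^p$ thus satisfies
\[
\Phi''(z)\ge p(p-1)|b|^2|a+zb|^{p-2}\ge p(p-1)|b|^2\max(1,z)^{p-2}.
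\]
Let $(\omega',\zeta')$ be an independent copy of $(\omega,\zeta)$. Using $\bbE[\zeta]=1$ and $\bbE[\zeta\omega]=\lambda'(\beta)$, we get
\[
\partial_\beta\bbE[\Phi(\zeta)]=\bbE\big[\Phi'(\zeta)\zeta(\omega-\lambda'(\beta))\big]=\tfrac12\bbE\big[\zeta\zeta'(\omega-\omega')(\Phi'(\zeta)-\Phi'(\zeta'))\big]\ge c|b|^2 ,
\]
with $c>0$ uniform on $J$, because $\omega$ is not constant.

We now bound the left-hand side of the lemma by $C|b|^2$. For the first term this follows from \eqref{sandwich} and \eqref{moments}. For the second, we may discard the indices with $a_i+b_i=0$. The inequality $x\log(x/t)-x+t\le(x-t)^2/t$ shows that $\Ent(\Psi)\le\bbE[(\Psi-t)^2]/t$ for every $t>0$. We apply this with $\Psi_i=w_i^2|w|^{p-2}$ and $t_i=(a_i+b_i)^2$. Setting $\alpha_i:=b_i/(a_i+b_i)\le1$, we have by \eqref{sandwich}
\[
\Big|\frac{\Psi_i}{t_i}-1\Big|=\big|(1+\alpha_i(\zeta-1))^2|w|^{p-2}-1\big|\le C(\alpha_i+|b|)(\zeta+\zeta^{-1})^5 .
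\]
Hence $\sum_i\Ent(\Psi_i)\le C\sum_it_i(\alpha_i^2+|b|^2)=2C|b|^2$.
\end{proof}

\subsection{Conclusion of the proof}

By monotone convergence, we may assume that the coefficients $c_{i,S}$ are bounded and that only finitely many of them are nonzero. We also assume that $\bV$ is not almost surely zero, and we give the value zero to all integrands on the event $\{\bV=0\}$, which depends only on $U$.

For $t\in[\beta,\beta']$ we set $\Theta(t):=\|\bV\|_{p,t}^p$ and $\Psi_i:=V_i^2|\bV|^{p-2}$, so that $\sum_i\Psi_i=|\bV|^p$. As a function of a single weight $\zeta_e$, the vector $\bV$ has the form $a+\zeta_eb$ with $b=\partial_e\bV$. Summing Lemma~\ref{onesite} over all sites, we obtain, at inverse temperature $t$,
\begin{equation}\label{lsi}
\bbE\big[|\nabla\bV|^2|\bV|^{p-2}\big]+\sum_e\sum_i\bbE\big[\Ent_e(\Psi_i)\big]\le C\,\Theta'(t),
\end{equation}
where $\Ent_e$ is the entropy with respect to $\omega_e$ alone.

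\begin{proof}[Proof of (i)]
By \eqref{lsi}, $\Theta$ is nondecreasing, which is the first claim. Choose $t\in[\beta,\beta']$ such that $\Theta'(t)\le\Theta(\beta')/(\beta'-\beta)$. By the first claim applied to $\nabla\bV$, H\"older's inequality and \eqref{lsi},
\[
\|\nabla\bV\|^p_{p,\beta}\le\|\nabla\bV\|_{p,t}^p\le\big(C\Theta'(t)\big)^{p/2}\,\Theta(t)^{1-p/2}\le C\,\Theta(\beta').\qedhere
\]
\end{proof}

\begin{proof}[Proof of (ii)]
Fix $t\in[\beta,\beta']$. Let $\Ent_B$ be the entropy associated with $\bbE_B$. The tensorization of entropy \cite[Chapter 4]{BLM13} states that $\Ent_B(\Psi)\le\sum_{e\in B\times\bbZ^d}\bbE_B[\Ent_e(\Psi)]$. Since the sets $B_j$ are disjoint, \eqref{lsi} shows that one of them, which we call $B$, satisfies
\begin{equation}\label{hbound}
h:=\frac1{\Theta(t)}\sum_i\bbE\big[\Ent_B(\Psi_i)\big]\le\frac CK\,\frac{\Theta'(t)}{\Theta(t)} .
\end{equation}
Let $\bQ$ and $\bQ'$ be the probability measures on pairs (index, environment) whose densities, with respect to the product of the counting measure and $\bbP$, are $\Psi_i/\Theta(t)$ and $\bbE_B[\Psi_i]/\Theta(t)$. Then $h=\cH(\bQ|\bQ')$.

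Set $T:=4e^{2h}$ and consider the event $\mathcal E:=\{V_i>T\,\bbE_BV_i\}$. Under $\bQ'$, the variables $\omega_e$ with $e\in B\times\bbZ^d$ have their original law and are independent of everything else. Markov's inequality thus gives $\bQ'(\mathcal E)\le1/T$, and by the entropy inequality
\[
\bQ(\mathcal E)\le\frac{h+\log2}{\log T}=\frac12 .
\]
Restricting to the complement of $\mathcal E$, and using the Cauchy--Schwarz and H\"older inequalities, we obtain
\[
\frac{\Theta(t)}2\le T\,\bbE\Big[|\bV|^{p-2}\sum_iV_i\,\bbE_BV_i\Big]\le T\,\bbE\big[|\bV|^{p-1}|\bbE_B\bV|\big]\le T\,\|\bV\|_{p,t}^{p-1}\,\|\bbE_B\bV\|_{p,t}.
\]
With $\mathcal M:=\max_j\|\bbE_{B_j}\bV\|_{p,\beta'}$, this and (i) give $\|\bV\|_{p,t}\le8e^{2h}\mathcal M$. In view of \eqref{hbound}, the function $g(t):=\log(\|\bV\|_{p,t}/(8\mathcal M))$ therefore satisfies
\[
g(t)\le\frac{C_0}K\,g'(t)\qquad\text{on }[\beta,\beta'],
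\]
where $C_0$ does not depend on $\bV$ or $K$. Thus $g(t)e^{-Kt/C_0}$ is nondecreasing, and $g(\beta)\le\theta^Kg(\beta')$ with $\theta:=e^{-(\beta'-\beta)/C_0}$. Exponentiating gives (ii).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{sep}}\label{appgauss}

\subsection{A decomposition of the field}

Let $\phi\ge0$ be a nonzero smooth radial function supported in the unit ball of $\bbR^D$, and let $\mathcal W$ be an $\bbR^d$-valued white noise on $(0,\infty)\times\bbR^D$. By scaling and rotation invariance, for a suitable constant $c_0$ the field
\[
X_v=c_0\int_0^\infty\!\!\int_{\bbR^D}\tau^{H-\frac{D+1}2}\Big[\phi\Big(\frac{v-y}\tau\Big)-\phi\Big(\frac{-y}\tau\Big)\Big]\mathcal W(\dd\tau,\dd y),\qquad v\in\bbR^D,
\]
satisfies \eqref{fbm}. Splitting the integral at $\tau=t$, we write
\begin{equation}\label{split}
X_v=\psi_v-\psi_0+h_v ,
\end{equation}
where $\psi$ comes from $\tau\le t$ and $h$ comes from $\tau>t$. These two fields are independent. The field $\psi$ is stationary, its coordinates have variance $ct^{2H}$, and its restrictions to sets at distance larger than $2t$ are independent. The law of $t^{-H}(\psi_{t\,\cdot},h_{t\,\cdot})$ does not depend on $t$.

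Take $t=1$. We have $h_0=0$, and the derivatives of $h$ of every positive order are stationary Gaussian fields with finite variance, because $H<1$. By Sobolev embedding, the $C^m$ norm of $h$ on the ball of radius $2$ has moments of all orders, for every $m$. The spectral density of each coordinate of $\psi$ is
\[
c\int_0^1\tau^{2H+D-1}|\widehat\phi(\tau k)|^2\dd\tau\ge c(1+|k|)^{-D-2H}.
\]
Consequently, a smooth compactly supported function $g$ belongs to the Cameron--Martin space of $\psi$, with
\begin{equation}\label{cm}
|g|_*^2\le C\int(1+|k|)^{D+2H}|\widehat g(k)|^2\dd k .
\end{equation}

\subsection{Proof of (iii) and (i)}

For (iii), take $t=r/4$. Then $\psi_v$ is independent of $h$ and of $(\psi_u)_{|u-v|\ge r}$, a family which includes $\psi_0$. Its density is bounded by $Cr^{-Hd}$, and the claim follows from \eqref{split}.

For (i) and (ii), we write $o_v:=\psi_v+h_v$, so that $X=o-\psi_0$. Suppose that the coordinates of $o$ on which $G$ depends are independent of $\psi_0$. Restricting to the event $\{|\psi_0|_\infty\le s/2\}$, we then have
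\begin{equation}\label{smear}
E[G(X+Z_s)]\ge\frac{P(|\psi_0|_\infty\le s/2)}{(2s)^d}\,E[\Gamma],\qquad\text{where }\ \Gamma:=\int_{|y|_\infty\le s/2}G(o-y)\,\dd y .
\end{equation}
For (i), take $t=1/4$ and $\cG:=\{|\psi_0|_\infty\le s/2\}$. Since $\psi_0$ has a bounded density and is independent of $(o_v)_{v\in\bbZ^D\setminus\{0\}}$, we have $E[G(X)\ind_\cG]\le CE[\Gamma]$, and \eqref{smear} concludes the proof.

\subsection{Proof of (ii)}

Take $t=R/4$ and set $\varrho:=\sqrt D\,r/t\le CL^{-\eps}$. For $L$ large we have $\varrho\le1$, and $(\psi_v)_{|v|_\infty\le r}$ is independent of $h$ and $(o_v)_{|v|_\infty>R}$ taken together. Let $\eta:=(\psi_v-\psi_0)_{v\in\Lambda_r}$, so that $X=\eta+h$ on $\Lambda_r$. Let $\vartheta$ be a smooth function which equals one on the unit ball and vanishes outside the ball of radius $2$.

We first claim that the conditional density of $\psi_0$ given $\eta$ is at most $Ct^{-Hd}$. It is enough to treat one coordinate. The residual $\psi_0-E[\psi_0|\eta]$ is a linear functional of $\psi$ which takes the value one on the function $\vartheta(\cdot/t)$. By \eqref{cm} and scaling, this function has Cameron--Martin norm at most $Ct^{-H}$. The variance of the residual is therefore at least $ct^{2H}$, which proves the claim.

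Next, let $|\cdot|_\eta$ and $\langle\cdot,\cdot\rangle_\eta$ be the Cameron--Martin norm and scalar product of the Gaussian vector $\eta$. We claim that the restriction of $h$ to $\Lambda_r$ satisfies, for every $k\ge1$,
\begin{equation}\label{hsmall}
E\big[|h|_\eta^k\big]\le C_k\,\varrho^{k(1-H)} .
\end{equation}
After rescaling to $t=1$, the set $\Lambda_r$ lies in the ball of radius $\varrho$, on which $h$ coincides with $g:=h\,\vartheta(\cdot/\varrho)$. As $g(0)=0$, we have $|h|_\eta\le|g|_*$. Write $g=\varrho\,\tilde g(\cdot/\varrho)$, where $\tilde g(y):=\varrho^{-1}h(\varrho y)\vartheta(y)$. Because $h_0=0$, the $C^m$ norm of $\tilde g$ is at most $C_m$ times that of $h$ on the ball of radius $2$, for every $m\ge1$. A change of variables in \eqref{cm} gives
\[
|g|_*^2\le C\varrho^{2-2H}\int(1+|k|)^{D+2H}|\widehat{\tilde g}(k)|^2\dd k,
\]
and \eqref{hsmall} follows.

Given $h$, the restriction of $X$ to $\Lambda_r$ has density $f_h(x):=\exp(\langle h,x\rangle_\eta-|h|_\eta^2/2)$ with respect to the law of $\eta$. Since $h$ is centered, Jensen's inequality and \eqref{hsmall} show that its unconditional density is at least $1/2$ everywhere, for $L$ large. Hence
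\begin{equation}\label{inner}
E\big[F(X)\ind_{\{f_h(X)\le2\}}\,\big|\,h\big]\le2E[F(\eta)]\le4E[F(X)].
\end{equation}
We set $\cG:=\{f_h(X)\le2\}\cap\{|\psi_0|_\infty\le s/2\}$. Given $h$, the variable $\log f_h(X)$ is Gaussian with mean $|h|_\eta^2/2$ and variance $|h|_\eta^2$. By \eqref{hsmall} and the inequality $s\ge L^\delta t^H$, we get $P(\cG^c)\le C_kL^{-k}$ for every $k$.

Finally, we integrate first over $\psi_0$ given $\eta$, $h$ and $(o_v)_{|v|_\infty>R}$, and then over $\eta$ using \eqref{inner}. This gives
\[
E[F(X)G(X)\ind_\cG]\le Ct^{-Hd}\,E\big[F(X)\ind_{\{f_h(X)\le2\}}\,\Gamma\big]\le Ct^{-Hd}\,E[F(X)]\,E[\Gamma].
\]
We conclude using \eqref{smear} and the bound $(s/t^H)^d\le CL^{2d\delta}$. \qed

\end{document}
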